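# Uniformly bounded orthonormal bases of holomorphic sections, and optimal polynomial meshes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shiffman's conjecture: for every positive Hermitian line bundle $L$ on a compact complex manifold $X$, the spaces $H^0(X,L^k)$ have orthonormal bases bounded independently of $k$. For homogeneous polynomials on the sphere of $\mathbb C^d$ we lower the known bound $\exp(\frac12 d\log d+O(d))$ to $C\sqrt{d\log d}$, which is optimal up to a factor $O(\sqrt{\log d})$. We also prove that every compact subset of $\mathbb C^m$ has optimal polynomial meshes. Both proofs start from the idea, used by Geller and Pesenson to construct Parseval frames, of applying a positive cubature formula of optimal size to products.

## 1. Results

Unless stated otherwise, $C$ and $c$ denote positive absolute constants.

### Bounded orthonormal bases

Rudin asked whether the homogeneous holomorphic polynomials of degree $n$ on the sphere of $\mathbb C^d$ have orthonormal bases bounded independently of $n$. Shiffman [Sh] conjectured the same for $H^0(X,L^k)$, for every positive line bundle on a compact Kähler manifold. Rudin's problem is the case $X=\mathbb{CP}^{d-1}$ with the Fubini–Study metric. The best previous results known to me are these.

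- Bourgain [B1, B2] solved Rudin's problem for $d=2,3$. In 2026, Gonçalves–Ferreira–Radziwiłł [GFR] and Wang–Zhang–Zhu [WZZ] solved it for all $d$, using quadratic exponential sums. The bound in [WZZ] is $\exp(\frac12d\log d+O(d))$.
- For general $X$, Shiffman [Sh] found bounded orthonormal systems spanning a fixed fraction of the dimension. Marzo and Ortega-Cerdà [MO] reached the fraction $1-\varepsilon$, with a bound depending on $\varepsilon$, and noted that their method cannot give a basis.
- For band-limited functions, [MO] gives the fraction $1-\varepsilon$ on compact two-point homogeneous spaces. On round spheres, full bases were obtained by He–Wang–Zhang–Zhu [HWZZ] and Dai–Ran [DR].

**Theorem 1 (Shiffman's conjecture).** *Let $(L,h)$ be a positive Hermitian holomorphic line bundle on a compact connected complex manifold $X$ of dimension $m\ge1$. Give $X$ the volume form of the curvature of $h$, normalized to have mass one. For all sufficiently large $k$, the space $H^0(X,L^k)$ has an orthonormal basis $(s_j)$ with*
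$$\max_j\|s_j\|_\infty\le C\sqrt{m\log(m+1)}.$$
*In particular, the spaces $H^0(X,L^k)$, $k\geq1$, have orthonormal bases bounded independently of $k$.*

**Theorem 2.** *For all $d\ge2$ and $n\ge1$, the homogeneous holomorphic polynomials of degree $n$ on $\mathbb C^d$ have a basis $(p_j)$, orthonormal for normalized surface measure on the unit sphere, with*
$$\max_j\|p_j\|_\infty\le C\sqrt{d\log(1+\min(d,n))}.$$

Every linear form of $L^2$ norm one has supremum $\sqrt d$. So the best constant in Rudin's problem lies between $\sqrt d$ and $C\sqrt{d\log d}$.

If the constant may depend on the manifold, neither positivity nor symmetry is needed.

**Theorem 3.** *Let $X$ be a compact connected manifold without boundary.*

*(a) Suppose $X$ is complex of dimension $m$, with a smooth volume form, and $L$ is a holomorphic line bundle with any smooth Hermitian metric. For $k\ge1$, every $N$-dimensional subspace of $H^0(X,L^k)$ has an orthonormal basis bounded by $A\sqrt{k^m/N}$.*

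*(b) Suppose $X$ is Riemannian of dimension $n$. For $\lambda\geq1$, let $E_\lambda$ be the span of the Laplace eigenfunctions with eigenvalue at most $\lambda^2$. Every $N$-dimensional subspace of $E_\lambda$ has an orthonormal basis bounded by $A\sqrt{\lambda^n/N}$.*

*The constant $A$ depends only on the geometric data.*

Thus uniformly bounded bases exist for the powers of every big line bundle, since then $\dim H^0(X,L^k)\gtrsim k^m$ for large $k$. By Weyl's law they exist for the spaces $E_\lambda$ on every closed Riemannian manifold. The problem for spherical harmonics of a single degree on $S^2$ (see [DR]) is not settled here.

### Optimal meshes

A compact set $K\subset\mathbb C^m$ has *optimal polynomial meshes* if there are sets $S_n\subset K$ with $|S_n|=O(n^m)$ such that $\max_K|p|\le A\max_{S_n}|p|$ whenever $\deg p\le n$, with $A$ independent of $n$. This includes compact subsets of $\mathbb R^m$.

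Kroó [Kr] conjectured that real convex bodies have optimal meshes, and Dai and Prymak [DP] proved it. Recent work treats uniformly perfect subsets of $\mathbb R$ [PV] and quasicircles [PPV]. For arbitrary compact sets, the best bound known to me, even for $m=1$, is $O((n\log n)^m)$ [BBCL].

**Theorem 4.** *Let $K\subset\mathbb C^m$ be nonempty and compact, $n\ge1$ and $0<\varepsilon\le1$. There is $S\subset K$ with $|S|\le18(27n/\varepsilon)^m$ such that every polynomial of degree at most $n$ satisfies*
$$\max_K|p|\le(1+\varepsilon)\max_S|p|.$$

### Method

Geller and Pesenson [GP] show that, on compact homogeneous manifolds, products of band-limited functions have comparable bandwidth. A positive cubature formula with $O(\dim)$ nodes therefore integrates these products, and this yields frames.

We apply such a cubature, exact up to constant factors, to the product of a function with a reproducing kernel. The nodes then control the supremum norm, and they also satisfy an upper frame bound of the right size. Passing from cubature to the supremum norm through a ratio of Christoffel functions is an idea of Bos and Vianello [BV].

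There are two new ingredients. One is a variational construction of a suitable measure on an arbitrary compact set (Section 5). The other is the following theorem.

**Theorem 5.** *Let $H$ be a real or complex Hilbert space of dimension $N$, and let $B\ge1$. Suppose the finite family $(v_i)\subset H$ satisfies*
$$|v_i|\le1,\qquad \sum_i|\langle x,v_i\rangle|^2\le B|x|^2\quad(x\in H).\tag{1}$$
*Then $H$ has an orthonormal basis $(e_j)$ with*
$$\max_{i,j}|\langle e_j,v_i\rangle|\le C_0\sqrt{\frac{1+\log B}{N}},$$
*where $C_0$ is absolute.*

The last step of its proof is a form of Olevskii's absorption scheme, as used in [B2]. Completing a system whose orthogonal complement has a small reproducing kernel also appears in [HWZZ, DR].

### Results we quote

For a finite-dimensional Hilbert space $V$ of functions, with orthonormal basis $(f_j)$, put
$$\kappa_V(x)=\sum_j|f_j(x)|^2=\max\{|f(x)|^2:f\in V,\ \|f\|=1\}.$$

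**(LT)** [LT, Theorem 1.1], based on the Marcus–Spielman–Srivastava theorem. Let $\mu$ be a probability measure on a subset $\Omega$ of a Euclidean space. Let $Z\subset L^2(\mu)$ be a real or complex function space of dimension $D$ with $\kappa_Z\le2D$ on $\Omega$. Then there are $x_1,\dots,x_M\in\Omega$, with $M\le CD$, such that
$$c\|g\|_2^2\le\frac1M\sum_i|g(x_i)|^2\le C\|g\|_2^2\qquad(g\in Z).$$

**(BSS)** [BSS, Theorem 3.1]. Let $\sigma$ be a finitely supported positive measure and $Y$ a space of real functions of dimension at most $D$. There is a positive measure $\nu$ on at most $9D$ points of $\operatorname{supp}\sigma$ such that
$$\int g^2d\sigma\le\int g^2d\nu\le4\int g^2d\sigma\qquad(g\in Y).$$

**(TCZ)** The Tian–Catlin–Zelditch expansion [Ze]. In the setting of Theorem 1, an orthonormal basis of $H^0(X,L^k)$ satisfies $\sum_j|s_j|^2=ak^m(1+O(1/k))$ uniformly on $X$, for a constant $a>0$.

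We also use Prékopa's theorem that marginals of log-concave functions are log-concave, and a kernel estimate from [GP] stated in Section 4.

## 2. Proof of Theorem 5

Call a family satisfying (1) *$B$-admissible*, and write $\ell=1+\log B$. Its orthogonal projection to any subspace is again $B$-admissible. Taking the trace in (1) gives
$$\sum_i|v_i|^2\le BN.\tag{2}$$

We first find a random vector that is almost orthogonal to every $v_i$ but has substantial variance in every direction.

**Lemma 6.** *Let $(v_i)$ be $B$-admissible in a space $E$ of dimension $n\ge1000$. There is a random unit vector $Y\in E$ such that $|\langle Y,v_i\rangle|^2\le72\ell/n$ for every $i$ and every outcome, and*
$$\mathbb E|\langle Y,u\rangle|^2\ge\frac{|u|^2}{2n}\qquad(u\in E).$$

**Proof.** The complex case follows from the real case. Regard $E$ as a real space of dimension $2n$, use the $B$-admissible family $(v_i,\sqrt{-1}\,v_i)$, and add the estimates for real and imaginary parts. So assume $E$ is real, and discard any zero vectors $v_i$.

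Put $t=\sqrt{2\log(10^4B)}$. Then $t+\pi/2\le6\sqrt\ell$. For a standard Gaussian variable $g$,
$$q:=\mathbb P(|g|>t)\le2\cdot10^{-4}/B.$$
Define
$$\chi(y)=\begin{cases}1,&|y|\le t,\\ \cos^2(|y|-t),&t<|y|<t+\pi/2,\\0,&\text{otherwise.}\end{cases}$$
This function is even and log-concave, and its derivative is Lipschitz. Let $\xi\in E$ be a random vector with density
$$p(x)=\text{const}\cdot e^{-|x|^2/2}\prod_i\chi(\langle x,v_i\rangle).$$
Then $|\langle\xi,v_i\rangle|\le6\sqrt\ell$ for all $i$. Fix a unit vector $u$.

*Upper moments.* By Prékopa's theorem, the density of $\langle\xi,u\rangle$ is the standard Gaussian density times an even log-concave function. Such a function is nonincreasing in $|y|$.

The product of the cutoffs is also nonincreasing along rays. Hence the density of $|\xi|$ is the density of the norm of a standard Gaussian vector times a nonincreasing function.

Reweighting the law of a nonnegative variable by a nonincreasing function can only decrease its moments. Therefore
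$$\mathbb E\langle\xi,u\rangle^4\le3,\qquad\mathbb E|\xi|^4\le n^2+2n.\tag{3}$$

*Lower variance.* We use the Cramér–Rao argument. Where $\chi>0$, put $\varphi=-\log\chi$. Then $\varphi'$ is continuous, $\varphi''=0$ for $|y|<t$, and $\chi\varphi''=2$ for $t<|y|<t+\pi/2$.

Let $\gamma_i$ be the centered Gaussian density of variance $|v_i|^2\le1$. Apply Prékopa's theorem with the $i$th cutoff omitted. It shows that $\langle\xi,v_i\rangle$ has density proportional to $\gamma_i\chi w_i$, where $w_i$ is even and nonincreasing in $|y|$. Hence
$$\mathbb E\varphi''(\langle\xi,v_i\rangle)\le\frac{2\int_{|y|>t}\gamma_iw_i}{\int_{|y|\le t}\gamma_iw_i}\le\frac{2q}{1-q}\le\frac{10^{-3}}B.$$
Write $p=e^{-\Psi}$ on the open convex set $\{p>0\}$. By (1),
$$\mathbb E\,\partial_u^2\Psi(\xi)=1+\sum_i\langle u,v_i\rangle^2\,\mathbb E\varphi''(\langle\xi,v_i\rangle)\le1.001.$$

The function $p$ is $C^{1,1}$ on $E$. Its derivatives of order at most two are bounded by a polynomial times $e^{-|x|^2/2}$, and they vanish almost everywhere outside $\{p>0\}$. Thus $\int\partial_u^2p=0$ and $\int\langle x,u\rangle\partial_up=-1$. These identities say that
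$$\mathbb E(\partial_u\Psi(\xi))^2=\mathbb E\,\partial_u^2\Psi(\xi),\qquad\mathbb E\big[\langle\xi,u\rangle\,\partial_u\Psi(\xi)\big]=1.$$
Cauchy–Schwarz now gives
$$\mathbb E\langle\xi,u\rangle^2\ge0.999.\tag{4}$$

*Normalization.* Summing (4) over an orthonormal basis gives $\mathbb E|\xi|^2\ge0.999n$. With (3),
$$\mathbb E(|\xi|^2-n)^2\le2n+0.002n^2\le0.004n^2.$$
So the event $\mathcal G=\{n/2\le|\xi|^2\le3n/2\}$ fails with probability at most $0.016$. By (3), (4) and Cauchy–Schwarz,
$$\mathbb E\big[\langle\xi,u\rangle^2\mathbf 1_{\mathcal G}\big]\ge0.999-\sqrt{3\cdot0.016}>\tfrac34.$$
Let $Y$ be $\xi/|\xi|$ conditioned on $\mathcal G$. Then $\langle Y,v_i\rangle^2\le36\ell/(n/2)$ and $\mathbb E\langle Y,u\rangle^2\ge\frac34\cdot\frac2{3n}$. ∎

Next we choose half of a basis so that every $v_i$ has length bounded away from one in the remaining half.

**Lemma 7.** *There is an absolute $N_0$ with the following property. Let $(v_i)$ be $B$-admissible in dimension $N\ge\max(N_0,B)$, and let $s=\lceil N/2\rceil$. Then there are orthonormal vectors $y_1,\dots,y_s$ such that, for all $i,j$,*
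$$|\langle y_j,v_i\rangle|^2\le\eta:=\frac{144\ell}N,\qquad|Qv_i|^2\le\frac{31}{32},$$
*where $Q$ is the orthogonal projection onto $\{y_1,\dots,y_s\}^\perp$.*

**Proof.** Since $B\le N$, we can choose an absolute $N_0\ge2000$ so that $\eta\log(2BN)\le1/32$.

Suppose $y_1,\dots,y_j$ have been chosen. Let $E_j$ be their orthogonal complement, and put
$$r_i(j)=|P_{E_j}v_i|^2,\qquad I_j=\{i:r_i(j)>\tfrac12\},\qquad\Phi_j=\sum_{i\in I_j}e^{r_i(j)/\eta}.$$
By (2), $|I_0|\le2BN$, so $\Phi_0\le2BNe^{1/\eta}$.

For $j<s$ we have $N/2\le\dim E_j\le N$. Apply Lemma 6 to the projected family in $E_j$, and put $\delta_i=|\langle Y,v_i\rangle|^2$. Then $\delta_i\le\eta$ for all $i$, and $\mathbb E\delta_i\ge1/(4N)$ for $i\in I_j$. Since $e^{-x}\le1-x/2$ on $[0,1]$,
$$\mathbb Ee^{-\delta_i/\eta}\le e^{-1/(8N\eta)}\qquad(i\in I_j).$$

The choice $y_{j+1}=Y$ gives $r_i(j+1)=r_i(j)-\delta_i$ and $I_{j+1}\subset I_j$. Some outcome therefore satisfies $\Phi_{j+1}\le e^{-1/(8N\eta)}\Phi_j$, and we select it.

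After $s\ge N/2$ steps, $\Phi_s\le2BNe^{15/(16\eta)}$. For $i\in I_s$ this gives
$$r_i(s)\le\tfrac{15}{16}+\eta\log(2BN)\le\tfrac{31}{32}.$$
For all other $i$ we have $r_i(s)\le1/2$. ∎

**Proof of Theorem 5.** Let $\theta=31/32$, and note that $\theta(1+\log(1/\theta))<1$. Enlarge $N_0$ so that
$$\beta:=\Big(\theta\,(1+\log(1/\theta))\,\frac{N_0}{N_0-1}\Big)^{1/2}<1.$$
Put $C_0=\max(\sqrt{N_0},\,12/(1-\beta))$. We use induction on $N$, for all $B$ simultaneously.

*Case $N<N_0$.* Any orthonormal basis works.

*Case $N_0\le N<B$.* Take a Haar-random orthonormal basis, and put $\tau^2=6\ell$. The standard bound for spherical caps gives, for $v_i\ne0$,
$$\mathbb P\big(|\langle e_j,v_i\rangle|>\tau/\sqrt N\big)\le2e^{-\tau^2/(2|v_i|^2)}\le2|v_i|^2e^{-\tau^2/2}.$$
The second inequality uses $|v_i|\le1$ and $\tau^2\ge2$. By (2), the sum of these probabilities over $i,j$ is at most $2BN^2e^{-3\ell}<1$. So some basis works.

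*Case $N\ge\max(N_0,B)$.* Apply Lemma 7. The range of $Q$ has dimension $N'=\lfloor N/2\rfloor$, and $(Qv_i/\sqrt\theta)$ is $(B/\theta)$-admissible there. By induction, this range has an orthonormal basis $(g_j)$ with
$$|\langle g_j,v_i\rangle|^2\le\frac{C_0^2\,\theta\,(\ell+\log(1/\theta))}{N'}\le\frac{2C_0^2\beta^2\ell}N.$$
The vectors $(y_j\pm g_j)/\sqrt2$ for $j\le N'$, together with $y_s$ if $N$ is odd, form an orthonormal basis of $H$. Their inner products with each $v_i$ have modulus at most
$$(12+\beta C_0)\sqrt{\ell/N}\le C_0\sqrt{\ell/N}.\qquad∎$$

**Remark.** The factor $\sqrt{\log B}$ is necessary. Split $\mathbb R^N$ into blocks of dimension $b$, and take a $\frac12$-net of at most $5^b$ points in the unit sphere of each block. This family is $5^b$-admissible. Every unit vector has inner product at least $\frac12\sqrt{b/N}$ with some member.

The net in a single block already forces this for some element of every orthonormal basis. Taking $b\approx\log_5N$ shows that the frame bound in (1) cannot be replaced by the assumption that there are $O(N)$ vectors.

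**Corollary 8.** *Let $V$ be an $N$-dimensional Hilbert space of functions, or of sections of a Hermitian line bundle. Let $B\geq1$, and suppose the points $x_1,\dots,x_M$ satisfy, for all $f\in V$,*
$$\|f\|_\infty\le A\max_i|f(x_i)|,\qquad\max_i|f(x_i)|^2\le R\|f\|^2,\qquad\sum_i|f(x_i)|^2\le BR\|f\|^2.$$
*Then $V$ has an orthonormal basis bounded by $C_0A\sqrt{R(1+\log B)/N}$.*

**Proof.** For sections, identify the fibre at each $x_i$ isometrically with $\mathbb C$. Apply Theorem 5 to the vectors representing the functionals $f\mapsto f(x_i)/\sqrt R$. ∎

## 3. Products and cubature: Theorems 1 and 2

**Proposition 9.** *Let $\Omega$ be a compact manifold with a probability measure of full support. Let $U,V,W$ be nonzero finite-dimensional spaces of continuous functions on $\Omega$ with $U\cdot V\subset W$. Put $Z=U+V+W$, $D=\dim Z$ and $N=\dim V$. Suppose that, everywhere on $\Omega$,*
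$$\kappa_Z\le2D,\qquad\kappa_V\le2N,\qquad0<\kappa_W\le3\kappa_U.$$
*Then $V$ has an orthonormal basis bounded by $C\sqrt{\log(2D/N)}$.*

**Proof.** Embed $\Omega$ in a Euclidean space, and take the points $x_1,\dots,x_M$ given by (LT) for $Z$.

Fix $f\in V$ and $x\in\Omega$. Choose $u\in U$ with $\|u\|_2=1$ and $|u(x)|^2=\kappa_U(x)$. Since $fu\in W$,
$$|f(x)|^2\kappa_U(x)\le\kappa_W(x)\|fu\|_2^2.$$
Apply the lower bound in (LT) to $fu$ and the upper bound to $u$. This gives
$$|f(x)|^2\le3\|fu\|_2^2\le\frac CM\sum_i|f(x_i)|^2|u(x_i)|^2\le C'\max_i|f(x_i)|^2.$$
The upper bound applied to $f$ gives $\sum_i|f(x_i)|^2\le C''D\|f\|_2^2$. Now use Corollary 8 with $R=2N$ and $B=\max(1,C''D/(2N))$. ∎

Put $N_k=\binom{k+m}m=\prod_{i=1}^m\frac{k+i}i$. For $m,n\geq1$,
$$\frac{N_{(m+1)n}}{N_{mn}}\le\Big(1+\frac1m\Big)^m\le e,\qquad\frac{N_{(m+1)n}}{N_n}\le(m+1)^m,\qquad N_{(m+1)n}\le(9n)^m.\tag{5}$$
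The first two bounds follow from the product formula, and the third from $\binom am\le(ea/m)^m$.

**Proof of Theorem 2.** Put $m=d-1$. Let $H_k$ be the space of homogeneous holomorphic polynomials of degree $k$, restricted to the sphere. These spaces are mutually orthogonal, and $H_kH_l\subset H_{k+l}$. Unitary invariance gives $\kappa_{H_k}\equiv N_k$. Take
$$U=H_{mn},\qquad V=H_n,\qquad W=H_{(m+1)n}.$$
Then $Z$ is the orthogonal sum of the distinct spaces in this list, so $\kappa_Z\equiv D$. By (5), $\kappa_W\le e\,\kappa_U$ and $D/N\le3\min(d,9n)^{d-1}$. Proposition 9 gives the stated bound. ∎

**Proof of Theorem 1.** Let $\Omega$ be the unit circle bundle of $L^{-1}$. Give it the probability measure determined by the normalized volume on $X$ and the uniform measure on the fibres.

A section $s$ of $L^k$ lifts to the function $\hat s(\zeta)=\zeta^{\otimes k}(s(x))$, where $\zeta$ lies over $x$. The lift preserves pointwise norms and inner products. Let $H_k$ be the space of lifts of $H^0(X,L^k)$. Then $H_kH_l\subset H_{k+l}$, and integration over the fibres shows that distinct $H_k$ are orthogonal.

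By (TCZ), both $\kappa_{H_k}$ and its integral $\dim H_k$ equal $ak^m(1+O(1/k))$. Take
$$U=H_{mk},\qquad V=H_k,\qquad W=H_{(m+1)k}.$$
For large $k$ we have $\kappa_Z\le2D$, $\kappa_V\le2N$ and $D/N\le4(m+1)^m$. Moreover $\kappa_W/\kappa_U\to(1+1/m)^m<3$ uniformly on $\Omega$. Proposition 9 gives the bound $C\sqrt{m\log(m+1)}$.

For the finitely many remaining $k$, choose any orthonormal bases. ∎

## 4. Proof of Theorem 3

Here we sample on a metric lattice, as in [GP, §4]. In this section, constants may depend on the geometric data.

In case (a), fix a Riemannian metric and put $n=2m$, $\rho=k^{-1/2}$. In case (b), put $\rho=1/\lambda$. We claim there is a fixed $\delta>0$ such that every $f$ in $H^0(X,L^k)$, respectively $E_\lambda$, has two properties.

1. For all $x$,
$$|f(x)|^2\le C\rho^{-n}\int_X\big(1+\operatorname{dist}(x,y)/\rho\big)^{-n-1}|f(y)|^2\,dy.$$
2. If $|f|$ attains its maximum at $x$, then $|f(y)|\ge c\|f\|_\infty$ whenever $\operatorname{dist}(x,y)\le\delta\rho$.

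*Case (a).* Around each $x$ there are centered holomorphic coordinates on a ball $|z|<r_0$ and a holomorphic frame $\mathbf e$ with $\big|\log|\mathbf e(z)|_h\big|\le C|z|^2$. To obtain it, multiply any frame by the exponential of an affine holomorphic function that removes the Taylor terms of order at most one. By compactness, $r_0$, $C$ and the distortion of the coordinates can be taken uniform in $x$.

Write $f=F\mathbf e^{\otimes k}$. On $|z|<r_0\rho$, the quantities $|f|$ and $|F|$ are comparable, uniformly in $k$. The sub-mean-value inequality gives property 1. If $x$ is a maximum point, then $|F|\le C|F(0)|$ on this ball, and the Cauchy estimates give property 2.

*Case (b).* Fix $\psi\in C_c^\infty(\mathbb R)$ equal to one on $[0,1]$, and let $\Delta\ge0$ be the Laplacian. By [GP, Theorem 7.1(b)], the kernel $T_\rho$ of $\psi(\rho^2\Delta)$ satisfies, for $0<\rho\le1$,
$$|T_\rho(x,y)|+\rho|\nabla_xT_\rho(x,y)|\le C\rho^{-n}\big(1+\operatorname{dist}(x,y)/\rho\big)^{-n-1}.$$
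The integral of the right side in $y$ is bounded, and $\psi(\rho^2\Delta)f=f$. Cauchy–Schwarz gives property 1. The gradient bound gives $\|\nabla f\|_\infty\le C\rho^{-1}\|f\|_\infty$, and hence property 2.

*Conclusion.* Let $S$ be a maximal $\delta\rho$-separated subset of $X$. Property 2 gives $\|f\|_\infty\le C\max_S|f|$. A ball of radius $2^j\rho$ contains $O(2^{jn})$ points of $S$, so
$$\sup_y\sum_{x\in S}\big(1+\operatorname{dist}(x,y)/\rho\big)^{-n-1}\le C.$$
Property 1 then gives $\sum_{x\in S}|f(x)|^2\le C\rho^{-n}\|f\|_2^2$. Apply Corollary 8 to the given subspace, with $R=C\rho^{-n}$ and $B=1$. ∎

## 5. Proof of Theorem 4

We want to repeat the product argument of Proposition 9. On an arbitrary compact set we are not given a measure with $\kappa_W\le3\kappa_U$, so we construct one. We maximize a difference of log-determinants, a variant of the Kiefer–Wolfowitz argument for optimal designs.

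After a dilation, $K$ lies in the closed unit polydisc. Let $\mathcal P_k$ be the space of polynomials of degree at most $k$. It has dimension $N_k=\binom{k+m}m$.

For a finite positive measure $\sigma$, let $G_k(\sigma)$ be the Gram matrix in $L^2(\sigma)$ of the monomials of degree at most $k$. When this matrix is positive definite, write $\kappa_k^\sigma$ for $\kappa_{\mathcal P_k}$ computed in $L^2(\sigma)$. Let $\tau$ be the Haar probability measure on the torus $\mathbb T^m$, so that $G_k(\tau)=I$.

The next lemma is a determinantal analogue of Macaulay's bound on the growth of Hilbert functions.

**Lemma 10.** *Let $\sigma\ge\tau$ be a finite measure on the closed unit polydisc. Then $N_k^{-1}\log\det G_k(\sigma)$ is nonincreasing in $k$.*

**Proof.** Order the monomials by degree, and then lexicographically. Let $d_\alpha>0$ be the $L^2(\sigma)$ distance from $z^\alpha$ to the span of the earlier monomials. Gram–Schmidt gives
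$$\det G_k(\sigma)=\prod_{|\alpha|\le k}d_\alpha^2.$$
Multiplication by $z_i$ preserves the order and does not increase the $L^2(\sigma)$ norm. Hence $d_\beta\le d_\alpha$ whenever $\beta\ge\alpha$ coordinatewise.

Let $\alpha$ be uniformly distributed on $\{|\alpha|\le k\}$, and append the coordinate $\alpha_0=k-|\alpha|$. Choose $i\in\{0,\dots,m\}$ with probability $(\alpha_i+1)/(k+m+1)$, and increase coordinate $i$ by one. Each $(\beta_0,\dots,\beta_m)$ with sum $k+1$ arises with probability
$$\sum_{i=0}^m\frac{\beta_i}{(k+m+1)N_k}=\frac1{N_{k+1}}.$$
So $\beta=(\beta_1,\dots,\beta_m)$ is uniform on $\{|\beta|\le k+1\}$, and $\beta\ge\alpha$. Taking expectations in $\log d_\beta^2\le\log d_\alpha^2$ proves the lemma. ∎

**Step 1: the measure.** Put $r=mn$ and $s=r+n$, and fix $0<\delta<1$. For finitely supported positive measures $\sigma$ on $K$, of arbitrary total mass, define
$$F(\sigma)=\log\det\big(I+\delta^{-1}G_s(\sigma)\big)-3\log\det\big(I+G_r(\sigma)\big).$$
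Apply Lemma 10 to $\tau+\sigma/\delta$, and use $N_s/N_r\le e$ from (5). This gives
$$\log\det(I+\delta^{-1}G_s)\le e\log\det(I+\delta^{-1}G_r)\le e\log\det(I+G_r)+eN_r\log(1/\delta).$$
Since $\det(I+G_r)\ge1+\operatorname{tr}G_r\ge1+\sigma(K)$,
$$F(\sigma)\le eN_r\log(1/\delta)-(3-e)\log(1+\sigma(K)).$$
Thus $F(\sigma)\to-\infty$ as $\sigma(K)\to\infty$.

The value $F(\sigma)$ is a continuous function of $G_s(\sigma)$, because $G_r$ is a submatrix of $G_s$. For each $T$, the matrices $G_s(\sigma)$ with $\sigma(K)\le T$ form the convex hull of a compact set in finite dimensions, and hence a compact set. So $F$ has a maximizer $\sigma$.

Add a point mass of weight $t\ge0$ at $x\in K$, and differentiate $F$ at $t=0$. The derivative is $\kappa_s^{\sigma+\delta\tau}(x)-3\kappa_r^{\sigma+\tau}(x)$, and it cannot be positive. Therefore
$$\kappa_s^{\sigma+\delta\tau}(x)\le3\kappa_r^{\sigma+\tau}(x)\qquad(x\in K).\tag{6}$$

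**Step 2: cubature for products.** Apply (BSS) to $\sigma$ and the real span of the real and imaginary parts of $\mathcal P_s$. We get a positive measure $\nu$ on a set $S_\delta\subset K$ of at most $18N_s$ points, with
$$\int|g|^2d\sigma\le\int|g|^2d\nu\le4\int|g|^2d\sigma\qquad(g\in\mathcal P_s).$$
If $\sigma=0$, take $\nu=0$ and let $S_\delta$ be any one point of $K$.

Let $p\in\mathcal P_n$ and $x\in K$. Choose $u\in\mathcal P_r$ with $\int|u|^2d(\sigma+\tau)=1$ and $|u(x)|^2=\kappa_r^{\sigma+\tau}(x)$. This value is positive because $\mathcal P_r$ contains the constants. Since $pu\in\mathcal P_s$, (6) gives
$$|p(x)|^2\le3\int|pu|^2\,d(\sigma+\delta\tau)\le3\int|pu|^2d\nu+3\delta\max_{\mathbb T^m}|p|^2\le12\max_{S_\delta}|p|^2+3\delta\max_{\mathbb T^m}|p|^2.$$

**Step 3: conclusion.** Repeating points if necessary, regard $S_\delta$ as an element of the compact space $K^{18N_s}$. Let $S$ be a subsequential limit as $\delta\to0$. By Step 2 and (5),
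$$|S|\le18(9n)^m,\qquad\max_K|p|\le4\max_S|p|\quad(p\in\mathcal P_n).$$
Finally, put $j=\lceil2/\varepsilon\rceil\le3/\varepsilon$ and apply this result in degree $jn$ to $p^j$. Since $4^{1/j}\le1+\varepsilon$, the theorem follows. ∎

## References

[B1] J. Bourgain, Applications of the spaces of homogeneous polynomials to some problems on the ball algebra, *Proc. Amer. Math. Soc.* 93 (1985), 277–283.

[B2] J. Bourgain, On uniformly bounded bases in spaces of holomorphic functions, *Amer. J. Math.* 138 (2016); arXiv:1506.05694.

[BBCL] T. Bloom, L. Bos, J.-P. Calvi, N. Levenberg, Polynomial interpolation and approximation in $\mathbb C^d$, *Ann. Polon. Math.* 106 (2012).

[BSS] J. Batson, D. Spielman, N. Srivastava, Twice-Ramanujan sparsifiers, *SIAM J. Comput.* 41 (2012).

[BV] L. Bos, M. Vianello, Tchakaloff polynomial meshes, *Ann. Polon. Math.* 122 (2019).

[DP] F. Dai, A. Prymak, Optimal polynomial meshes exist on any multivariate convex domain, *Found. Comput. Math.* 24 (2024).

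[DR] F. Dai, J. Ran, Uniformly bounded real orthonormal bases of spherical harmonics and spherical polynomials, arXiv:2612.12442.

[GFR] F. Gonçalves, J. P. Ferreira, M. Radziwiłł, Uniformly bounded orthonormal bases of homogeneous polynomials on the complex sphere, arXiv:2610.14160.

[GP] D. Geller, I. Z. Pesenson, Band-limited localized Parseval frames and Besov spaces on compact homogeneous manifolds, *J. Geom. Anal.* 21 (2011); arXiv:1002.3841.

[HWZZ] M. He, P. Wang, F. Zhang, Z. Zhu, Uniformly bounded real spherical harmonic bases in dimensions three and higher, arXiv:2611.41316.

[Kr] A. Kroó, On optimal polynomial meshes, *J. Approx. Theory* 163 (2011).

[LT] I. Limonova, V. Temlyakov, On sampling discretization in $L_2$, *J. Math. Anal. Appl.* 515 (2022); arXiv:2009.10789.

[MO] J. Marzo, J. Ortega-Cerdà, Uniformly bounded orthonormal polynomials on the sphere, *Bull. Lond. Math. Soc.* 47 (2015); arXiv:1405.5417.

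[PPV] D. Pinasco, J. P. Pinasco, M. V. Venuti, Optimal polynomial meshes on quasicircles via conformal scale comparison, arXiv:2611.32577.

[PV] D. Pinasco, M. V. Venuti, Optimal polynomial meshes beyond geometric boundary regularity via Green sublevels, arXiv:2608.27618.

[Sh] B. Shiffman, Uniformly bounded orthonormal sections of positive line bundles on complex manifolds, *Contemp. Math.* 644 (2015); arXiv:1404.1508.

[WZZ] P. Wang, F. Zhang, Z. Zhu, Rudin's problem on uniformly bounded homogeneous orthonormal bases, arXiv:2610.29946.

[Ze] S. Zelditch, Szegő kernels and a theorem of Tian, *Int. Math. Res. Not.* (1998), 317–331.
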